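\documentclass{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ch}{\mathbf{c}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\Vert #1\Vert}

\begin{document}

\title[The Harris--Luck criterion for the magnetization]{The Harris--Luck criterion for the magnetization of aperiodic quantum Ising chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

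\begin{abstract}
We study the phase transition of ferromagnetic quantum Ising chains modulated by a primitive substitution, at arbitrary modulation strength, and prove the Harris--Luck criterion for the bulk order parameter. If the fluctuations of the couplings are bounded, as they are for the Fibonacci chain, then the spontaneous magnetization vanishes with Onsager's exponent $1/8$, with an amplitude that is a continuous function on the hull. Moreover, the multi-spin correlations at and near the critical point, and the Lee--Yang zeros, have the same scaling limits as in the homogeneous chain. If the fluctuations are logarithmic, the order and disorder parameters have no common site-independent exponent. In all remaining cases the smallest magnetization in a critical chain decays faster than any power of its length.
\end{abstract}

\maketitle

\section{Introduction}

The Fibonacci quantum Ising chain is a basic model of a magnetic quasicrystal. Yessen \cite{Y} showed that its one-fermion spectrum is a multifractal Cantor set, and the trace map has since produced a detailed spectral theory of this and related models \cite{DMY, DGY}. The question that first led physicists to the model \cite{DS, Tr} is of a different kind: does aperiodic order change the nature of the phase transition?

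Luck \cite{Lu} predicted the answer. Onsager's critical behavior should survive when the partial sums of $\log(J_n/h_n)$ are bounded, where $J_n$ are the couplings and $h_n$ the transverse fields. It should become nonuniversal when these sums grow logarithmically, and give way to essential singularities when they grow faster. This is the \emph{Harris--Luck criterion}. It has been confirmed by exact calculations for the low-energy spectrum, the specific heat and the surface magnetization \cite{Tr, HGB, ITKS}. The bulk spin is harder to treat, because it is a product of a macroscopic number of fermions, and the evidence about it has come from numerics and approximate renormalization \cite{DS, BBT, OFV}. In this paper we prove the criterion for the bulk spin.

\subsection{Bounded fluctuations}

Gallone and Mastropietro \cite{GM} proved universality of the \emph{energy} correlations for planar Ising models with weak analytic quasi-periodic disorder. For layered models, Chelkak, Hongler and Mahfouf \cite{CHM} expressed the magnetization through Hankel determinants, and remarked that no asymptotics were known in general, especially for singular continuous spectrum. Conformal covariance of spin correlations in the homogeneous quantum chain is due to Li and Mahfouf \cite{LM}. For critical models on s-embeddings, Chelkak and Wei \cite{CW} indicate a route to the convergence of spin correlations \emph{divided by one-arm probabilities}. A statement of that type leaves the size of the normalization undetermined.

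We find the exact asymptotics of the magnetization and of the spin correlations, at the critical point and on both sides of it. The proof rests on two observations. First, the magnetization of any finite chain is a Fredholm determinant $\det(1-K)$, where $K\geq0$ is controlled by two Weyl functions on the imaginary energy axis. The Cantor spectrum is therefore never encountered. Second, a spin divided by its expectation is encoded by an \emph{orthogonal} projection in a discrete Sobolev space of order $-1/2$. This reduces the scaling limit to strong convergence of projections.

\subsection{Unbounded fluctuations}

For logarithmic fluctuations, Berche, Berche and Turban \cite{BBT} observed numerically that the bulk magnetic exponent can depend on the site. We prove an inequality, valid for every chain, which bounds the ratio of the disorder parameter to the order parameter from below. It is Parseval's identity in the same Sobolev space. It rules out Onsager's behavior for every substitution chain with unbounded fluctuations, however weak the modulation.

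\section{Substitution sequences, the hull and fluctuations of the couplings}

Throughout, $c$ and $C$ denote positive constants, and $f\asymp g$ means $cg\leq f\leq Cg$.

\subsection{Chains and their weights}

A \emph{chain} is a sequence $\ch=(J_n,h_n)_{n\in\Z}$ with values in a compact subset of $(0,\infty)^2$. Its \emph{hull} $\Omega$ is the closure of the set of its translates $T^n\ch$ in the product topology. Define $W$ by $W_0=0$ and $W_n-W_{n-1}=\log(J_n/h_n)$, and put
\[
\Gamma(\ell)=\sup_{|m-n|\leq\ell}|W_m-W_n|,\qquad \alpha_n=J_n^{-2}e^{2W_n},\qquad \beta_n=e^{-2W_n}.
\]
Note that $h_n^2\alpha_n\beta_{n-1}=1$. For finite $I\subset\Z$ let $\alpha(I)=\sum_I\alpha_n$, $\beta(I)=\sum_I\beta_n$ and $Z(I)=\sqrt{\alpha(I)\beta(I)}$. Adding a constant to $W$ multiplies $\alpha$ and $\beta$ by reciprocal constants and does not affect $Z$.

The \emph{dual chain} $\ch^*$ is given by $J^*_n=h_{n+1}$, $h_n^*=J_n$. Up to such constants, its weights are $\alpha^*_n=\beta_n$ and $\beta^*_n=\alpha_{n+1}$.

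\begin{defn}
A chain is \emph{regular} if there are $\bar\alpha,\bar\beta,C>0$ and $\gamma\in(0,1]$ such that, for all finite intervals $I$,
\begin{equation}\label{eq:reg}
\big|\alpha(I)-\bar\alpha|I|\big|+\big|\beta(I)-\bar\beta|I|\big|\leq C|I|^{1-\gamma}.
\end{equation}
Its \emph{velocity} is $v=(\bar\alpha\bar\beta)^{-1/2}$.
\end{defn}

If $\ch$ is regular, then $W$ is bounded and $\ch^*$ is regular. All elements of the hull are regular, with the same $v$ and $\gamma$ and with uniform constants. The ratio $\bar\beta/\beta_{-1}$ is a uniform limit of local functions, so it is continuous on $\Omega$.

For example, a smooth function $(J,h)$ on a torus, sampled along a Diophantine rotation, gives a regular chain if $\log(J/h)$ has mean zero. To see this, solve the cohomological equation for $\log(J/h)$, and then for $\alpha-\bar\alpha$ and $\beta-\bar\beta$.

\subsection{Substitution chains}

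Let $\zeta$ be a primitive substitution on a finite alphabet, with Perron eigenvalue $\lambda>1$ and letter frequencies $\nu_b$; see \cite{Q} for background. A \emph{substitution chain} is given by $J_n=J(x_n)$, $h_n=h(x_n)$, where $x$ belongs to the two-sided subshift of $\zeta$ and $J,h$ are positive functions on the alphabet. We always scale $h$ so that
\begin{equation}\label{eq:crit}
\sum_b\nu_b\log\big(J(b)/h(b)\big)=0,
\end{equation}
which is the usual condition for criticality.

\begin{prop}\label{prop:tri}
Every substitution chain satisfies exactly one of the following.
\begin{enumerate}[i.]
\item $\Gamma$ is bounded. In this case the chain is regular.
\item $\Gamma(\ell)\asymp\log\ell$ for large $\ell$. In this case there is $z>1$ such that, for every $k$, there are four consecutive intervals of length $\asymp\lambda^k$ which have comparable $\alpha$-weights, comparable $\beta$-weights, and $Z\geq c\lambda^{zk}$.
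\item $\Gamma(\ell)/\log\ell\to\infty$.
\end{enumerate}
In every case, for each $\ell\geq 1$ there are $i\leq j\leq i+C\ell$ with $W_i-W_j\geq\Gamma(\ell)$.
\end{prop}

\begin{proof}
We use return words, in the spirit of Host \cite{H}. Passing to a power of $\zeta$, assume that $\zeta(a)$ begins with $a$, and let $u=\lim\zeta^k(a)$. The sequences $x$ and $u$ have the same factors, so we work with $u$. For a factor $w$, let $W(w)$ be the increment of $W$ across $w$.

Cutting $u$ before each $a$ decomposes it into \emph{return words} $r$, of finitely many types. Hence $u$ is also a concatenation of the words $\zeta^k(r)$, which we call \emph{$k$-blocks}. A $k$-block has length $\asymp\lambda^k$ and begins with $\zeta^k(a)$, and a $(k+1)$-block consists of boundedly many $k$-blocks. Fix $P$ such that $\zeta^P(a)$ contains every word $ra$.

Let $\Delta_k=\max_r|W(\zeta^k(r))|$. Each sequence $k\mapsto W(\zeta^k(r))$ is eventually a sum of polynomials times exponentials. A fixed linear combination of $d$ consecutive values isolates any one of these terms. So there are three possibilities:
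\begin{enumerate}[(a)]
\item $\Delta_k\leq C\varrho^k$ for some $\varrho<1$;
\item $\Delta_k$ is bounded, and $\max_{k\leq j<k+d}\Delta_j\geq c$ for large $k$;
\item $\max_{k\leq j<k+d}\Delta_j\to\infty$.
\end{enumerate}

Assume (a). If a $k$-block ends at $n$, one passes from $n$ to $0$ through boundedly many $j$-blocks for each $j\geq k$, so $W_n=O(\varrho^k)$. Thus $W$ is bounded, and the $\beta$-weight of a $k$-block is determined by its type up to a factor $1+O(\varrho^k)$. Among $L$ consecutive return words, each type occurs $\nu_rL+O(L^{1-\gamma'})$ times, for some $\gamma'>0$; this is the standard discrepancy bound for primitive substitutions \cite{Ad, Q}. Therefore, for $|I|\geq\lambda^k$,
\[
\beta(I)=\bar\beta_k|I|\Big(1+O\big(\varrho^k+(\lambda^k/|I|)^{\gamma'}\big)\Big),\qquad\bar\beta_k\asymp1.
\]
Letting $|I|\to\infty$ shows that $\bar\beta_k=\bar\beta+O(\varrho^k)$. The choice $\lambda^k\asymp|I|^{1/2}$ then gives \eqref{eq:reg} for $\beta$, and $\alpha$ is treated in the same way. On any finite interval, the function $W$ of $x$ is a copy of that of $u$ shifted by a bounded constant. Taking a subsequential limit of these constants gives \eqref{eq:reg} for $x$.

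For (b) and (c), put $Z_k(b)=Z(\zeta^k(b))$ and $\Phi_k=\lambda^{-k}\sum_b\nu_bZ_k(b)$. By Cauchy--Schwarz, $Z$ is superadditive on disjoint sets. Hence $\Phi_k$ is nondecreasing and $Z_k(a)\geq\lambda^{k-P}\Phi_{k-P}$. The word $\zeta^{k+P}(a)$ contains two copies of $\zeta^k(a)$ on which $W$ differs by $\pm\Delta_k$. The union of these copies has $Z=2Z_k(a)\cosh\Delta_k$. Consequently
\[
\Phi_{k+P}\geq\Phi_k+c(\cosh\Delta_k-1)\Phi_{k-P}\geq\big(1+c(\cosh\Delta_k-1)\big)\Phi_{k-P}.
\]
It follows that $Z_k(a)\geq c\lambda^{zk}$ for some $z>1$ in case (b), and for every $z$ in case (c). Since $Z(I)\leq C|I|e^{\Gamma(|I|)}$, we obtain $\Gamma(\ell)\geq c\log\ell$ in case (b), and statement iii in case (c).

In case (b), a factor of length $\lambda^k$ is, apart from boundedly many letters, a union of boundedly many $j$-blocks for each $j\leq k$. So $\Gamma(\ell)=O(\log\ell)$. Each $k$-block consists of boundedly many $(k-P)$-blocks, includes one of each type, and $W$ changes by $O(1)$ across each of them. Hence consecutive $k$-blocks have comparable weights, which proves ii.

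Finally, let $|w|\leq\ell$ and $|W(w)|=\Gamma(\ell)$. If $W(w)\leq0$, the last claim is clear. Otherwise choose $k$ with $\lambda^k\asymp\ell$ such that $\zeta^k(a)$ contains $w$. By \eqref{eq:crit}, some return word satisfies $W(\zeta^k(r))\leq0$. The word $\zeta^k(ra)$ then contains two copies of $w$ between which $W$ drops by at least $\Gamma(\ell)$.
\end{proof}

If all eigenvalues of $\zeta$ other than $\lambda$ have modulus less than one, then \eqref{eq:crit} gives (a), so the chain is regular. This includes the Fibonacci chain of \cite{Y}, where $\zeta(a)=ab$, $\zeta(b)=a$, the field $h$ is constant, and $J(a),J(b)>0$ are arbitrary.

\section{Description of the model and main results}

Let $\Lambda=(n_-,n_+)$ be a finite interval and $\delta\in\R$. Write $\sigma_n=\sigma_n^{(x)}$ and $\sigma_n^{(z)}$ for the Pauli matrices at $n\in\Lambda$, set $\sigma_{n_\pm}=1$, and consider
\[
\mathcal H=-\frac12\sum_{n_-\leq n<n_+}J_n\sigma_n\sigma_{n+1}-\frac{e^{-\delta}}2\sum_{n_-<n<n_+}h_n\sigma_n^{(z)}.
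\]
Let $\sigma_n(t)=e^{-t\mathcal H}\sigma_ne^{t\mathcal H}$. We denote by $\av{\sigma_{n_1}(t_1)\cdots\sigma_{n_k}(t_k)}_{\Lambda,\delta}$ the ground state expectation, with the factors arranged in order of increasing time. By the Griffiths inequalities (Appendix \ref{app}), these numbers are nonnegative and decrease as $\Lambda$ grows. Their limits define $\av{\cdot}_{\Z,\delta}$. In particular, $\av{\sigma_n}_{\Z,\delta}$ is the spontaneous magnetization at $n$.

\subsection{Regular chains}

Fix a regular chain, with hull $\Omega$ and velocity $v$. A \emph{scaling regime} consists of a sequence $\ep\to0$, of chains $\ch_\ep\in\Omega$, and of parameters depending on $\ep$, such that:
\begin{itemize}
\item $\delta/\ep\to\mu\in\R$;
\item either $\ep\Lambda$ converges to a bounded open interval $\I$, or $\Lambda=\Z$ and $\I=\R$;
\item $(\ep n_j,v\ep t_j)\to(x_j,\tau_j)\in\I\times\R$ for $1\leq j\leq k$;
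\item either the $\tau_j$ are distinct, or $k=2$, $t_1=t_2$ and $x_1\neq x_2$.
\end{itemize}

\begin{thm}\label{thm:univ}
There are functions $F_{\mu,\I}$, independent of the chain, with the following property. For every regular chain there is a continuous function $A:\Omega\to(0,\infty)$ such that, in every scaling regime,
\[
\frac{\av{\sigma_{n_1}(t_1)\cdots\sigma_{n_k}(t_k)}_{\Lambda,\delta}}{\ep^{k/8}\prod_jA(T^{n_j}\ch_\ep)}\longrightarrow F_{\mu,\I}(x_1,\tau_1,\dots,x_k,\tau_k).
\]
For the constant chain $J_n=h_n=v$ one has $A=1$.
\end{thm}

Thus the $F_{\mu,\I}$ are the scaling functions of the homogeneous chain. Since $\ch_\ep$ is arbitrary, the convergence is uniform over the hull.

\begin{cor}\label{cor:exp}
Let $\ch$ be regular, for instance a Fibonacci chain of any modulation strength, and put $A_n=A(T^n\ch)$. Then $\av{\sigma_n}_{\Z,\delta}=0$ for $\delta\leq0$, and, uniformly in the sites,
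\begin{align*}
\av{\sigma_n}_{\Z,\delta}&=(1+o(1))\,A_n\,(2\delta)^{1/8}&&\text{as }\delta\downarrow0,\\
\av{\sigma_m\sigma_n}_{\Z,0}&=(1+o(1))\,c_0\,A_mA_n\,|m-n|^{-1/4}&&\text{as }|m-n|\to\infty.
\end{align*}
Here $c_0=0.645\ldots$ is the constant of the homogeneous chain.
\end{cor}

We next consider a longitudinal field. For continuous, compactly supported $\psi\geq0$ on $\R^2$, define the time-ordered exponential
\[
\mathbf Z_\ep(H)=\Big\langle\exp\Big(Hv\ep^{15/8}\sum_n\int\psi(\ep n,v\ep t)\,\sigma_n(t)\,dt\Big)\Big\rangle_{\Z,0},\qquad H\in\mathbb C.
\]
Its zeros are the Lee--Yang zeros of the critical chain.

\begin{cor}\label{cor:LY}
Let $\ch$ be regular with uniquely ergodic hull, and let $\bar A$ be the mean of $A$. Then $\mathbf Z_\ep(H)\to\mathbf Z(\bar AH)$ locally uniformly as $\ep\to0$, where the entire function $\mathbf Z$ depends only on $\psi$. In particular, the Lee--Yang zeros converge to those of $\mathbf Z$ divided by $\bar A$.
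\end{cor}

\subsection{The criterion}

Define the critical \emph{order parameter} at scale $\ell$ by
\[
m_n(\ell)=\av{\sigma_n}_{(n-\ell,n+\ell),0},\qquad m_n(0)=1.
\]
The \emph{disorder parameter} $m_n^*(\ell)$ is the same quantity for the dual chain.

\begin{thm}\label{thm:luck}
For a substitution chain, the three cases of Proposition \ref{prop:tri} give the following behavior.
\begin{enumerate}[i.]
\item If $\Gamma$ is bounded, then Theorem \ref{thm:univ} applies, and $m_n(\ell)\asymp m_n^*(\ell)\asymp\ell^{-1/8}$ uniformly in $n$.
\item If $\Gamma(\ell)\asymp\log\ell$, then for some $z>1$ and all $\ell\geq1$,
\[
\sup_nm_n^*(\ell)\geq c\,\ell^{(z-1)/2}\inf_nm_n(C\ell).
\]
The same holds with $m$ and $m^*$ interchanged.
\item If $\Gamma(\ell)/\log\ell\to\infty$, then $\inf_nm_n(C\ell)\leq C\ell^{9/4}e^{-\Gamma(\ell)/2}$.
\end{enumerate}
Consequently, there is an exponent $x$ such that both $m_n(\ell)$ and $m_n^*(\ell)$ are $\ell^{-x+o(1)}$ uniformly in $n$ if and only if $\Gamma$ is bounded, and then $x=1/8$.
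\end{thm}

\begin{rem}
We do not compute the local exponents in case ii, and in general our conclusion there concerns the pair $m,m^*$. For self-dual chains it concerns $m$ alone.

Here is an example. Let $u$ be the Fibonacci sequence, let $p(a)\neq p(b)$ be positive, and take $h_n=p(u_{2n-1})$, $J_n=p(u_{2n})$. The cube of the Fibonacci substitution acts on pairs of letters by
\begin{gather*}
ab\mapsto(ab)(aa)(ba)(ba),\qquad ba\mapsto(ab)(aa)(ba)(ab),\\
aa\mapsto(ab)(aa)(ba)(ba)(ab).
\end{gather*}
This substitution is primitive and reverses the sign of $W(w)$. The return word $(ab)(aa)(ba)(ba)$ has $W\neq0$, so we are in case ii. Every factor of $u$ occurs at positions of both parities, so $m$ and $m^*$ take the same values. Hence the magnetization of this chain has no site-independent exponent.
\end{rem}

\section{Proofs of main results}

\subsection{Free fermions: a brief outline}\label{sec:fermions}

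In this subsection and the next, the chain is arbitrary, $\Lambda$ is finite, and $e^{-\delta}$ is absorbed into $h$. We recall the solution of Lieb, Schultz and Mattis \cite{LSM, Pf}.

There are Majorana operators $a_i,b_i$, indexed by the bonds $n_-\leq i<n_+$, with $\sigma_i\sigma_{i+1}=\ii a_ib_i$ and $\sigma_i^{(z)}=\ii b_{i-1}a_i$. Thus
\[
\mathcal H=-\frac{\ii}2\sum_{i,j}a_iD_{ij}b_j,\qquad(Df)_i=J_if_i-h_if_{i-1},\qquad\sigma_n=\prod_{i<n}\ii a_ib_i,
\]
where $f_{n_--1}=0$. The matrix $D$ is lower triangular, and
\begin{equation}\label{eq:Dinv}
(D^{-1})_{ji}=\sqrt{\beta_j\alpha_i}\quad(i\leq j).
\end{equation}
When $\delta$ is displayed, the right side acquires the factor $e^{-\delta(j-i)}$.

Let $D=U|D|$ be the polar decomposition, and put $\bar a=\ii U^*a$. The ground state obeys Wick's theorem. For $t\leq t'$ and $E=e^{-(t'-t)|D|}$, its contraction matrices are
\begin{equation}\label{eq:contr}
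\av{b(t)b(t')}=\av{\bar a(t)b(t')}=E,\qquad\av{b(t)\bar a(t')}=\av{\bar a(t)\bar a(t')}=-E.
\end{equation}
Let $Q=Q_n$ project onto the coordinates $i<n$. Then
\begin{equation}\label{eq:M}
M_n:=\av{\sigma_n}_\Lambda=\det\big(QUQ|_{\ran Q}\big).
\end{equation}
We write $R_\omega=(|D|^2+\omega^2)^{-1}$, so that $|D|^{-1}=\frac2\pi\int_0^\infty R_\omega\,d\omega$.

\subsection{The magnetization and the Weyl functions}

Fix $n$. Let $D_L$ and $D_R$ be the diagonal blocks of $D$ with indices $i<n$ and $i\geq n$. For $\omega>0$ define the \emph{Weyl functions}
\[
g_L(\omega)=\omega\av{e_{n-1},(D_L^*D_L+\omega^2)^{-1}e_{n-1}},\qquad g_R(\omega)=\omega\av{e_n,(D_RD_R^*+\omega^2)^{-1}e_n},
\]
and put $q=h_n^2g_Lg_R$ and $p=q/(1+q)$. Reflecting the chain about $n$ preserves $M_n$ and exchanges $g_L$ with $g_R$. With $S=|D_L|$ and $e=e_{n-1}$, let
\[
y_\omega=\omega\Big(\frac2{\pi g_L(\omega)}\Big)^{1/2}S^{1/2}(S^2+\omega^2)^{-1}e.
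\]
These vectors depend only on the left half of the chain.

\begin{prop}\label{prop:det}
We have
\[
M_n=\det\Big(1-\int_0^\infty p(\omega)\,y_\omega y_\omega^*\,\frac{d\omega}\omega\Big).
\]
Moreover, $\norm{y_\omega}^2\leq1/\pi$ and
\begin{equation}\label{eq:ybound}
y_\omega y_\omega^*\leq\frac2\pi\,\frac{\omega S}{S^2+\omega^2},\qquad\text{so that}\qquad\int_0^\infty y_\omega y_\omega^*\,\frac{d\omega}\omega\leq1.
\end{equation}
\end{prop}

\begin{proof}
Since $QD=D_LQ$, formula \eqref{eq:M} gives $M_n=\det(S^{1/2}Q|D|^{-1}QS^{1/2})$; this step appears in \cite{CHM}. Taking the Schur complement of the right block of $D^*D+\omega^2$, we find
\[
QR_\omega Q=\big(S^2+\omega^2+h_n^2\omega g_R\,ee^*\big)^{-1}=r-\frac{\omega p}{g_L}\,ree^*r,\qquad r=(S^2+\omega^2)^{-1}.
\]
Integration over $\omega$ yields the formula. The bound on $\norm{y_\omega}$ follows from $Sr\leq1/(2\omega)$. Inequality \eqref{eq:ybound} follows from $ree^*r\leq\av{e,re}r=(g_L/\omega)r$.
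\end{proof}

\begin{lem}\label{lem:comp}
Consider two finite chains that agree to the left of $n$, or agree to the right of $n$. Let $g$ be the Weyl function of the common half, and suppose that $p,p'\leq1-c$. Then
\[
\log M_n-\log M_n'=-\int_0^\infty(p-p')\,\kappa\,\frac{d\omega}\omega,\qquad0\leq\kappa\leq\frac1{\pi c}.
\]
Suppose that along a sequence of such pairs, with $c$ fixed and for some scale factors $s>0$, the functions $g(s\omega)$, $p(s\omega)$, $p'(s\omega)$ converge pointwise, the first to a positive finite limit. Then $\kappa(s\omega)$ converges pointwise, and its limit is determined by these three limits.
\end{lem}

\begin{proof}
By reflection we may assume that the left half is common. Define $Y$ on $L^2(d\omega/\omega)$ by $Yf=\int f(\omega)y_\omega\,d\omega/\omega$. By \eqref{eq:ybound}, $\norm Y\leq1$. Put $p_t=tp+(1-t)p'$. Differentiating $\log\det(1-Yp_tY^*)$ in $t$ gives the formula, with
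\[
\kappa(\omega)=\int_0^1\av{y_\omega,(1-Yp_tY^*)^{-1}y_\omega}\,dt\in\Big[0,\frac1{\pi c}\Big].
\]
Let $\rho$ be the spectral measure of $S$ and $e$. The operator $B=Y^*Y$ has kernel
\[
B(\omega,\omega')=\frac2\pi\,\frac{\omega\omega'}{\sqrt{g(\omega)g(\omega')}}\int\frac{\xi\,d\rho(\xi)}{(\xi^2+\omega^2)(\xi^2+\omega'^2)}\in\Big[0,\frac1\pi\Big],
\]
and
\begin{equation}\label{eq:kappa}
\kappa(\omega)=B(\omega,\omega)+\int_0^1\av{B(\omega,\cdot),\,p_t(1-Bp_t)^{-1}B(\omega,\cdot)}\,dt.
\end{equation}
These expressions are unchanged if $\omega$ and $\xi$ are rescaled together, or if $\rho$ is multiplied by a constant. So we may take $s=1$.

Convergence of $g$ implies weak convergence of $d\rho/(1+\xi^2)$ on $[0,\infty]$. Hence $B(\omega,\omega')$ converges pointwise. By \eqref{eq:ybound},
\[
\int_{\omega'\notin[1/L,L]}B(\omega,\omega')^2\,\frac{d\omega'}{\omega'}\leq\frac2{\pi L}\av{y_\omega,(S^{-1}+S)y_\omega}\leq\frac{\omega+\omega^{-1}}L.
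\]
Therefore $B(\omega,\cdot)$ converges in $L^2(d\omega'/\omega')$. Since $\norm B\leq1$, the operators $B$ converge strongly. As $\norm{Bp_t}\leq1-c$, we can pass to the limit in \eqref{eq:kappa}.
\end{proof}

\subsection{Asymptotics of the magnetization}

We return to regular chains and display $\delta$ again. Call a scaling regime \emph{gapped} if $\I$ is bounded, or if $\mu>0$ and $\Lambda=\Z$. In the second case we replace $\Z$ by finite intervals $\Lambda$ with $\ep\Lambda\to\R$, chosen so large that all correlations under consideration change by $o(\ep^{k/8})$. In a gapped regime, \eqref{eq:Dinv} and Schur's test give
\begin{equation}\label{eq:gap}
\norm{D^{-1}}\leq C/\ep.
\end{equation}
Let $\ep n\to x\in\I$. Let $g_L^0$ and $g_R^0$ be the Weyl functions at $n$ of the constant chain $J=h=v$, with the same $\Lambda$ and $\delta$.

\begin{lem}\label{lem:weyl}
If $\omega+\ep$ is small enough, then with $\eta=(\omega+\ep)^{\gamma/2}$,
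\[
g_L=\frac{\beta_{n-1}}{\bar\beta}\,g_L^0\,(1+O(\eta)),\qquad g_R=\frac{\alpha_n}{\bar\alpha}\,g_R^0\,(1+O(\eta)).
\]
\end{lem}

\begin{proof}
We have $\omega/g_L=\min\{\norm{D_Lu}^2+\omega^2\norm u^2:u_{n-1}=1\}$. Put $w_i=e^{-2\delta(i-n+1)}$ and substitute $u_i=\sqrt{w_i\beta_i/\beta_{n-1}}\,f_i$. This gives
\[
\frac{\omega\beta_{n-1}}{g_L}=\min\sum_{n_-\leq i<n}w_i\Big[\frac{(f_i-f_{i-1})^2}{\alpha_i}+\omega^2\beta_if_i^2\Big],
\]
the minimum being taken over $f$ with $f_{n_--1}=0$ and $f_{n-1}=1$.

Split the sum into intervals $I_j$ of length $\asymp\ell=(\omega+\ep)^{-1/2}$. Let $\hat f_j$ be the value of $f$ at the right end of $I_j$. Replacing $w_i$ by a constant $\hat w_j$ on $I_j$ changes the form by a factor $1+O(\ep\ell)$. By Cauchy--Schwarz,
\[
\sum_{I_j}\beta_i(f_i-\hat f_j)^2\leq C\ell^2\sum_{I_j}(f_i-f_{i-1})^2/\alpha_i.
\]
So replacing $f_i^2$ by $\hat f_j^2$ in the second term changes the form by a factor $1+O(\omega\ell)$. We now minimize over the remaining values of $f$ and use \eqref{eq:reg}. Up to a further factor $1+O(\ell^{-\gamma})$, the form becomes
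\[
\bar\beta\sum_j\hat w_j\Big[\frac{v^2(\hat f_j-\hat f_{j-1})^2}{|I_j|}+\omega^2|I_j|\hat f_j^2\Big].
\]
The constant chain leads to the same expression with $\bar\beta=1$. This proves the first formula. The second is its mirror image.
\end{proof}

The functions $g^0$ are explicit. Take $v=1$, let $h=e^{-\delta}$, and let $N\geq c/\ep$ be the number of bonds in the half under consideration. Define $\theta>0$ by $2h\cosh\theta=1+h^2+\omega^2$. Using the solution $\sinh(j\theta)$ of the difference equation, we get
\[
\frac\omega{g^0(\omega)}=\frac{1+\omega^2-h^2}2+\frac12\sqrt{((1-h)^2+\omega^2)((1+h)^2+\omega^2)}\,\coth N\theta.
\]
Hence, with $d=\lim\ep N\in(0,\infty]$,
\begin{gather}
g^0(\ep\omega)\to\frac\omega{\mu+\sqrt{\omega^2+\mu^2}\coth\big(d\sqrt{\omega^2+\mu^2}\big)}>0,\label{eq:g1}\\
\frac\omega{g^0(\omega)}=\frac{\omega^2}2+\omega\sqrt{1+\omega^2/4}+O(\ep)\qquad(\omega\geq\ep).\label{eq:g2}
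\end{gather}
Also $g^0(\omega)\leq\omega\norm{D_L^{-*}e}^2\leq C\omega/\ep$ by \eqref{eq:Dinv}. Together these give
\begin{equation}\label{eq:g3}
g^0(\omega)\leq C\min(1,\omega/\ep,1/\omega).
\end{equation}

\begin{prop}\label{prop:one}
Theorem \ref{thm:univ} holds for $k=1$ in gapped regimes, with $F_{\mu,\I}>0$.
\end{prop}

\begin{proof}
We compare three chains on $\Lambda$. The first is $\ch_\ep$ and the third is the constant chain. The second has the left half of the first, the right half of the third, and the field $e^{-\delta}v(\bar\beta/\beta_{n-1})^{1/2}$ at $n$.

By Lemma \ref{lem:weyl} and the identity $h_n^2\alpha_n\beta_{n-1}=1$, both $q_1$ and $q_2$ equal $q_3(1+O(\eta))$ for small $\omega$. For all $\omega$ we have $q_i\leq C\omega^{-2}$. In view of \eqref{eq:g3}, it follows that $p_i\leq1-c$ and that, for small $\omega_1$,
\[
\int_0^{\omega_1}|p_i-p_j|\,\frac{d\omega}\omega\leq C\omega_1^{\gamma/2}+C\ep^{\gamma/2}\log\frac1\ep.
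\]

Suppose that $T^n\ch_\ep\to\ch'\in\Omega$. By strong resolvent convergence, all the Weyl functions converge pointwise to those of the corresponding half-infinite chains with $\delta=0$. Apply Lemma \ref{lem:comp} with $s=1$ to the first and second chains, and then to the second and third. We conclude that the ratio $M_n^{(1)}/M_n^{(3)}$ converges to a positive number $A(\ch')$ that depends only on $\ch'$. Since this holds along every sequence with $T^n\ch_\ep\to\ch'$, the function $A$ is continuous. By compactness of $\Omega$,
\[
M_n^{(1)}\big/\big(A(T^n\ch_\ep)M_n^{(3)}\big)\to1
\]
in every gapped regime.

It remains to treat the constant chain. Its ground state does not depend on $v$, so let $v=1$. By Pfeuty's formula \cite{Pf},
\begin{equation}\label{eq:pf}
\av{\sigma_n}_{\Z,\delta}=(1-e^{-2\delta})^{1/8}\qquad(\delta>0).
\end{equation}
Take as a reference the constant chain with $\delta=\ep$, on a finite interval so long that its magnetization is $(2\ep)^{1/8}(1+o(1))$ and $d=\infty$ on both sides. Pass from the third chain to the reference by replacing one half at a time.

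By \eqref{eq:g2} and \eqref{eq:g3}, in each step $p,p'\leq1-c$ and $|p-p'|(\ep\omega)\leq C\min(\omega^2,\omega^{-1})$. Lemma \ref{lem:comp} with $s=\ep$, together with \eqref{eq:g1}, shows that $\ep^{-1/8}M_n^{(3)}$ has a positive limit depending only on $\mu$, $\I$ and $x$.
\end{proof}

\subsection{Spins as orthogonal projections}

For a finite chain let $\PP=\PP_n$ be the orthogonal projection onto $|D|^{-1/2}\ran Q_n$. Its kernel is $|D|^{1/2}\ker Q_n$. Put
\[
\Pi=|D|^{1/2}\PP|D|^{-1/2},\qquad\Ss=\Pi+\Pi^*,\qquad\RR=\Pi-\Pi^*.
\]
An index $j$ on these operators refers to the site $n_j$. The next lemma belongs to the family of determinant formulas for Ising correlations described in \cite{Pa}. What matters for us is that it involves only $|D|$ and the projections $\PP_j$.

\begin{lem}\label{lem:wick}
Let $t_1\leq\dots\leq t_k$. Let $\mathbf E$ be the $k\times k$ block matrix with entries $e^{-(t_l-t_j)|D|}$ for $j<l$, and zero otherwise. Let $\Ss$ and $\RR$ also denote the block diagonal matrices with entries $\Ss_j$ and $\RR_j$, and put $\mathbf F=(1+\mathbf E\Ss)^{-1}\mathbf E$. Then
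\begin{equation}\label{eq:wick}
\Big(\frac{\av{\sigma_{n_1}(t_1)\cdots\sigma_{n_k}(t_k)}}{M_{n_1}\cdots M_{n_k}}\Big)^2=\det(1-\mathbf F^*\RR\,\mathbf F\RR).
\end{equation}
If $k=2$, $t_1=t_2$ and $n_1<n_2$, the right side equals
\begin{equation}\label{eq:equal}
\det\big(1-\PP_1|D|^{-1}(1-\PP_2)|D|\PP_1\big)^2.
\end{equation}
\end{lem}

\begin{proof}
Let $Q'=U^*QU$. Since $QU=D_LQ|D|^{-1}$, we have $\ker Q'=|D|\ker Q$. So $\Pi$ is the oblique projection onto $\ran Q$ along $\ker Q'$.

By Wick's theorem, the squared correlation is the determinant of the antisymmetric matrix of contractions, acting on $\bigoplus_j(\ran Q_j'\oplus\ran Q_j)$. By \eqref{eq:contr}, its $j$th diagonal block is the first of the matrices
\[
\begin{pmatrix}0&Q_j'Q_j\\-Q_jQ_j'&0\end{pmatrix},\qquad N_j=\begin{pmatrix}0&-\Pi_j^*\\\Pi_j&0\end{pmatrix}.
\]
This block has determinant $M_{n_j}^2$. Its inverse, extended by zero, is $N_j$.

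With $\mathbf x=(1,1)^t$ and $\mathbf y=(-1,1)^t$, the off-diagonal part is the compression of $\mathbf G=\mathbf E\otimes\mathbf{xy}^t-\mathbf E^*\otimes\mathbf{yx}^t$. Hence the left side of \eqref{eq:wick} is $\det(1+\mathbf GN)$, where $N=\bigoplus N_j$. We have
\[
\mathbf y^tN\mathbf x=-\mathbf x^tN\mathbf y=\Ss,\qquad\mathbf x^tN\mathbf x=-\mathbf y^tN\mathbf y=\RR.
\]
Therefore
\[
\det(1+\mathbf GN)=\det\begin{pmatrix}1+\mathbf E\Ss&-\mathbf E\RR\\-\mathbf E^*\RR&1+\mathbf E^*\Ss\end{pmatrix}.
\]
Both diagonal blocks are unipotent, and taking a Schur complement gives \eqref{eq:wick}.

In the last case the determinant is $\det(1-\RR_1\RR_2)$. Since $\Pi_1\Pi_2=\Pi_2\Pi_1=\Pi_1$, we have $\RR_1\RR_2=Y_1+Y_2$, where $Y_1=\Pi_1(1-\Pi_2^*)$, $Y_2=\Pi_1^*(1-\Pi_2)$ and $Y_1Y_2=0$. So it equals $\det(1-Y_1)\det(1-Y_2)$. By cyclicity and transposition, each factor is the determinant in \eqref{eq:equal}.
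\end{proof}

Now consider a gapped regime. For the rest of this subsection we replace $D$ by $D/(v\ep)$ and $t_j$ by $v\ep t_j$. This does not change $\PP$, $\Pi$ or $\mathbf E$.

We embed the domain of $D$ isometrically in $L^2(\R)$ by sending $e_j$ to the normalized indicator of a cell of length $\ep\beta_j/\bar\beta$. The cells are placed consecutively, with cell $0$ starting at the origin. We embed the target space of $D$ in the same way, using cells of length $\ep\alpha_j/\bar\alpha$. All operators are extended by zero. By \eqref{eq:reg}, cell $j$ lies at $\ep j+o(1)$ when $\ep j$ is bounded.

By \eqref{eq:Dinv}, $V_\ep=D^{-1}$ becomes the integral operator whose kernel on cell $j$ times cell $i$ is $e^{-\delta(j-i)}\mathbf 1_{i\leq j}$. Dominated convergence and \eqref{eq:gap} show that $V_\ep\to V$ and $V_\ep^*\to V^*$ strongly. Here $V=\mathfrak d^{-1}$, where $\mathfrak d=d/dx+\mu$ acts on $L^2(\I)$, with zero boundary value at the left end if $\I$ is bounded.

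It follows that $G_\ep=|D|^{-1}=(V_\ep V_\ep^*)^{1/2}$ converges strongly to $G=|\mathfrak d|^{-1}$. The same holds for every continuous function of $G_\ep$.

\begin{lem}\label{lem:proj}
If $\ep n\to x\in\I$, then $\PP_n$ converges strongly to the orthogonal projection $\PP_x$ onto the closure of $G^{1/2}L^2(\I\cap(-\infty,x))$. If $n_1\leq n_2$, $\ep n_j\to x_j\in\I$ and $\omega\geq0$, then $(1-\PP_{n_2})R_\omega\PP_{n_1}$ has rank at most one and converges in norm.
\end{lem}

\begin{proof}
Let $f_-,f_+\in L^2(\I)$ be supported to the left and to the right of $x$, respectively. The vectors $G_\ep^{1/2}Q_nf_-\in\ran\PP_n$ converge to $G^{1/2}f_-$.

Since $V_\ep$ is lower triangular, the vectors $G_\ep^{-1/2}V_\ep(1-Q_n)f_+$ lie in $\ker\PP_n$. They converge to $G^{-1/2}Vf_+$. Indeed, replacing $G_\ep^{-1/2}$ by $(G_\ep+\eta)^{-1/2}$ changes $G_\ep^{-1/2}V_\ep$ by at most $\eta^{1/2}$ in norm, uniformly in $\ep$.

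On $L^2(\I)^\perp$ we clearly have $\PP_n\to0$. So for the first claim it suffices to show that the vectors $G^{1/2}f_-$ and $G^{-1/2}Vf_+$ span a dense subspace of $L^2(\I)$.

Let $w$ be orthogonal to all $G^{1/2}f_-$. Then $u=G^{1/2}w$ belongs to the domain of $|\mathfrak d|^{1/2}$ and vanishes to the left of $x$. The semigroup $e^{-t\mathfrak d}$ consists of right translations multiplied by $e^{-\mu t}$. Its averages over $0<t<s$ converge strongly to the identity as $s\to0$, both on $L^2(\I)$ and on the domain of $\mathfrak d$. By interpolation, they also do so on the domain of $|\mathfrak d|^{1/2}$. The averages $u_s$ of $u$ belong to the domain of $\mathfrak d$ and vanish to the left of $x$. Hence $u_s=Vf_+$ for some $f_+$, and $w=\lim G^{-1/2}u_s$. This proves the first claim.

For $f\in\ran Q_{n_1}$ and $g\in\ker Q_{n_2}$ we have
\begin{equation}\label{eq:block}
\av{|D|^{1/2}g,R_\omega|D|^{-1/2}f}=\av{g,R_\omega f}.
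\end{equation}
An off-diagonal block of the inverse of a Jacobi matrix has rank at most one. So the same is true of $O_\ep=(1-\PP_{n_2})R_\omega\PP_{n_1}$. These operators and their adjoints converge strongly. The limit $O$ is nonzero, by the limiting form of \eqref{eq:block} and the positivity of the Green function of $\mathfrak d^*\mathfrak d+\omega^2$. Choose $f,g$ with $\av{g,Of}\neq0$. Then $O_\ep=(O_\ep f)(O_\ep^*g)^*/\av{g,O_\ep f}$, which converges in norm.
\end{proof}

\begin{prop}\label{prop:multi}
In a gapped regime, $\av{\prod_j\sigma_{n_j}(t_j)}/\prod_jM_{n_j}$ converges to a limit that depends only on $\mu$, $\I$ and the points $(x_j,\tau_j)$.
\end{prop}

\begin{proof}
The ratio is nonnegative, so it is enough to treat its square.

Suppose first that the $\tau_j$ are distinct, and let $\eta>0$ be less than half of their smallest difference. Take a factor $e^{-\eta|D|}$ from each side of $\mathbf E$ and attach it to $\Ss$ and $\RR$. Then \eqref{eq:wick} holds with $t_l-t_j$ replaced by $t_l-t_j-2\eta$, and with
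\[
\tilde\Ss_j=e^{-\eta|D|}\Ss_je^{-\eta|D|},\qquad\tilde\RR_j=e^{-\eta|D|}\RR_je^{-\eta|D|}
\]
in place of $\Ss_j$ and $\RR_j$. The operators $|D|^{\pm1/2}e^{-\eta|D|}$ are continuous functions of $G_\ep$. By Lemma \ref{lem:proj}, $\tilde\Ss_j$ converges strongly. So do the new $\mathbf F$ and $\mathbf F^*$, which are polynomials in strongly convergent operators.

Let $K_j=[G_\ep^2,\PP_j]=(1-\PP_j)R_0\PP_j-\PP_jR_0(1-\PP_j)$. By Lemma \ref{lem:proj}, it converges in trace norm. Between eigenvectors of $|D|$ with eigenvalues $\xi$ and $\xi'$, the matrix element of $\RR_j$ is $-(\xi\xi')^{3/2}/(\xi+\xi')$ times that of $K_j$. Hence
\[
\tilde\RR_j=-\int_\eta^\infty|D|^{3/2}e^{-s|D|}\,K_j\,|D|^{3/2}e^{-s|D|}\,ds.
\]
Since $\norm{|D|^{3/2}e^{-s|D|}}^2\leq Cs^{-3}$, the operators $\tilde\RR_j$ converge in trace norm. Therefore \eqref{eq:wick} converges.

Suppose now that $k=2$, $t_1=t_2$ and $x_1<x_2$. Let $O(\omega)=(1-\PP_2)R_\omega\PP_1$. Since $(1-\PP_2)\PP_1=0$,
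\[
(1-\PP_2)|D|^{-1}\PP_1=\frac2\pi\int_0^\infty O(\omega)\,d\omega,\qquad(1-\PP_2)|D|\PP_1=-\frac2\pi\int_0^\infty\omega^2O(\omega)\,d\omega.
\]
We claim that $\norm{O(\omega)}\leq C(1+\omega)^{-4}$. Given this, both operators converge in trace norm by Lemma \ref{lem:proj}, and \eqref{eq:equal} converges.

For $\omega\leq1$ the claim follows from \eqref{eq:gap}. For $\omega\geq1$, write $f=D^*f'$ in \eqref{eq:block}, where $f'\in\ran Q_{n_1}$. By \eqref{eq:gap}, $\norm{f'}\leq C\norm{|D|^{-1/2}f}$ and $\norm g\leq C\norm{|D|^{1/2}g}$. Thus
\[
\norm{O(\omega)}\leq C\norm{(1-Q_{n_2})R_\omega D^*Q_{n_1}}.
\]
Now $R_\omega D^*$ is a block of $(\mathcal D-\ii\omega)^{-1}$, where $\mathcal D=\left(\begin{smallmatrix}0&D\\D^*&0\end{smallmatrix}\right)$. We use the Combes--Thomas argument. For small $c$, conjugation by the weight $(1+c\ep\omega)^i$ changes $\mathcal D$ by at most $\omega/2$ in norm. The last norm is therefore at most $2\omega^{-1}(1+c\ep\omega)^{-(n_2-n_1)}$. This is $O(\omega^{-4})$, because $n_2-n_1\geq c/\ep$.
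\end{proof}

\subsection{Proof of Theorem \ref{thm:univ} and its corollaries}

In gapped regimes the theorem follows from Propositions \ref{prop:one} and \ref{prop:multi}. It remains to consider $\Lambda=\Z$ and $\mu\leq0$.

Let $\Lambda_L=(-\lceil L/\ep\rceil,\lceil L/\ep\rceil)$, where $L\geq L_0=1+2\max|x_j|$. For small $\ep$, we increase $\av{\sigma_{n_j}}_{\Lambda_L,\delta}$ by raising $\delta$ to $\ep/L$ and shrinking $\Lambda_L$ to the interval of radius $L/(2\ep)$ about $n_j$. Proposition \ref{prop:one}, applied with $\ep/L$ in place of $\ep$, then gives
\[
\av{\sigma_{n_j}}_{\Lambda_L,\delta}\leq C(\ep/L)^{1/8},
\]
with $C$ independent of $L$. The correlation in $\Lambda_L$ of any $l$ of our points is at most its value in $\Lambda_{L_0}$, which is $O(\ep^{l/8})$. For odd $l$, the Gaussian inequality \eqref{eq:gauss} improves this to $CL^{-1/8}\ep^{l/8}$.

The correlation on $\Z$ lies between those on $\Lambda_L$ with free and with plus boundary conditions. Using Lemma \ref{lem:bc} for even $k$, and the bound just obtained for odd $k$, we get
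\[
0\leq\av{\textstyle\prod_j\sigma_{n_j}(t_j)}_{\Lambda_L,\delta}-\av{\textstyle\prod_j\sigma_{n_j}(t_j)}_{\Z,\delta}\leq CL^{-1/8}\ep^{k/8}
\]
for small $\ep$. Let $\ep\to0$ and then $L\to\infty$. This proves the theorem, with $F_{\mu,\R}=\lim_LF_{\mu,(-L,L)}$. \qed

\begin{proof}[Proof of Corollary \ref{cor:exp}]
For $\delta\leq0$ we have $\av{\sigma_n}_{\Z,\delta}\leq m_n(\ell)\leq C\ell^{-1/8}$ for every $\ell$. For the two formulas, apply Theorem \ref{thm:univ} to translates of $\ch$, with $\ep=\delta$ and $\ep=1/|m-n|$ respectively. The limits are identified from the constant chain, by \eqref{eq:pf} and Pfeuty's asymptotics $\av{\sigma_0\sigma_n}_{\Z,0}\sim c_0|n|^{-1/4}$ \cite{Pf}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:LY}]
Theorem \ref{thm:univ} with $\ep=1/|t|$ gives $\av{\sigma_n(0)\sigma_n(t)}_{\Z,0}\leq C|t|^{-1/4}$, uniformly in $n$. By Cauchy--Schwarz the same bound holds for $\av{\sigma_m(0)\sigma_n(t)}_{\Z,0}$. By \eqref{eq:gauss}, odd correlations vanish, and the rescaled even ones are bounded by a sum over pairings of products of the locally integrable functions $C|\tau_i-\tau_j|^{-1/4}$. In particular, the $k$th derivative of $\mathbf Z_\ep$ at zero is at most $C^k(k-1)!!$.

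Fix distinct $\tau_j$. The convergence in Theorem \ref{thm:univ} holds along all sequences. It is therefore locally uniform in the $x_j$, and the limit is continuous in them. The averages of $A_n$ over long intervals converge uniformly to $\bar A$. By dominated convergence, the $k$th derivative of $\mathbf Z_\ep$ at zero tends to $\bar A^k\int F_{0,\R}\,\psi^{\otimes k}$. This proves locally uniform convergence. The statement about zeros follows from Hurwitz's theorem.
\end{proof}

\subsection{Proof of Theorem \ref{thm:luck}}

The following inequality holds for every chain. The quantity $Z$ that appears in it is a measure of the inverse energy gap; compare \cite{ITKS}.

\begin{prop}\label{prop:pars}
Let $i\leq r\leq r'\leq l\leq j$ and $N=j-i+1$. Suppose that, for some $\theta>0$,
\[
\alpha([i,r])\geq\theta\alpha([i,j]),\qquad\alpha([r',l])\geq\theta\alpha([i,j]),\qquad\beta([l,j])\geq\theta\beta([i,j]).
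\]
Then
\[
\sum_{n=r'}^j\frac{m_n^*(n-r)^2}{m_n(N)\,m_{n+1}(N)}\geq c\,\theta^{7/2}Z([i,j]),
\]
where $c>0$ depends only on a lower bound for the couplings $J_n$.
\end{prop}

\begin{proof}
Use the notation of Section \ref{sec:fermions}, with $\Lambda=(i,j+1)$ and $\delta=0$. Normalize $W$ so that $\alpha_i=1$. By \eqref{eq:Dinv}, the vector $\varphi=D^{-1}e_i$ has entries $\sqrt{\beta_n}$. Write $Z=Z([i,j])$.

\emph{Step 1: an identity.} Factor $|D|^{-1}=R^*R$, with $R$ upper triangular, and put $\hat\varphi=(R^*)^{-1}\varphi$. Then $U=LR$, where $L=DR^*$ is lower triangular. By \eqref{eq:M}, with $M_i=M_{j+1}=1$, we have $M_{n+1}/M_n=L_{nn}R_{nn}=J_nR_{nn}^2$.

Let $C_n=\av{\sigma_{i+1}^{(z)}\cdots\sigma_n^{(z)}}$. By Wick's theorem, $C_n$ is, up to sign, the minor of $U$ with rows $i+1,\dots,n$ and columns $i,\dots,n-1$. The $(n,i)$ entry of the inverse of $Q_{n+1}UQ_{n+1}$ equals $\pm C_n/M_{n+1}$ by Cramer's rule. It also equals $(L^{-1}e_i)_n/R_{nn}=\hat\varphi_n/R_{nn}$. Hence
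\begin{equation}\label{eq:pars}
\hat\varphi_n^2=\frac{C_n^2}{J_nM_nM_{n+1}}.
\end{equation}

\emph{Step 2: an upper bound.} By Kramers--Wannier duality, $C_n=\av{\sigma_i^*\sigma_n^*}$ in the dual chain on $[i,j]$ with free ends. Let $n\geq r$. Switching off the dual field at $r$ increases this correlation, and makes it factor as $\av{\sigma_i^*\sigma_r^*}\av{\sigma_r^*\sigma_n^*}$. The second factor is at most $m_n^*(n-r)$. The first is the surface magnetization, which by Peschel's formula \cite{Pe} equals
\[
\Big(\sum_{s=i}^r\ \prod_{t=i}^{s-1}\frac{J_t^2}{h_{t+1}^2}\Big)^{-1/2}=\alpha([i,r])^{-1/2}.
\]
Also $M_n\geq m_n(N)$. By \eqref{eq:pars}, the sum in the proposition is therefore at least $c\,\alpha([i,r])\sum_{n\geq r'}\hat\varphi_n^2$.

\emph{Step 3: a lower bound.} We have $|D|=R^{-1}(R^*)^{-1}$, and $(R^*)^{-1}$ is lower triangular. So for every $g$ supported in $[r',j]$, Cauchy--Schwarz gives
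\[
\sum_{n\geq r'}\hat\varphi_n^2\geq\frac{\av{|D|\varphi,g}^2}{\av{g,|D|g}}.
\]
Take $g_n=\varphi_nf_n$, where $f_n=0$ for $n<r'$, $f_n=\alpha([r',n])/\alpha([r',l])$ for $r'\leq n\leq l$, and $f_n=1$ for $n\geq l$. Then
\[
\av{g,|D|g}\leq\norm g\,\norm{Dg}\leq\beta([i,j])^{1/2}\alpha([r',l])^{-1/2}.
\]

The matrix $R_\omega$ has nonnegative entries, and they decrease with $\omega$. Hence $\varphi-\omega^2R_\omega\varphi=J_iR_\omega e_i\geq0$ entrywise. By \eqref{eq:Dinv}, also $R_\omega\varphi\leq R_0\varphi\leq Z^2\varphi$ entrywise. It follows that
\[
|D|\varphi=\frac2\pi\int_0^\infty(\varphi-\omega^2R_\omega\varphi)\,d\omega\geq\frac2\pi\int_0^{1/Z}(1-\omega^2Z^2)\,d\omega\;\varphi=\frac4{3\pi Z}\,\varphi.
\]
Thus $\av{|D|\varphi,g}\geq c\,\beta([l,j])/Z$. Combining this with Step 2, the sum in the proposition is at least
\[
c\,\frac{\alpha([i,r])\,\alpha([r',l])^{1/2}\beta([l,j])^2}{Z^2\beta([i,j])^{1/2}}\geq c\,\theta^{7/2}Z.\qedhere
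\]
\end{proof}

We can now prove Theorem \ref{thm:luck}. In case i, both $\ch$ and $\ch^*$ are regular. The claim follows from Proposition \ref{prop:one} with $\ep=1/\ell$, $\delta=0$ and $\I=(-1,1)$.

In case ii, take the four intervals $I_1,\dots,I_4$ of Proposition \ref{prop:tri}, with lengths between $\ell$ and $C\ell$. Apply Proposition \ref{prop:pars} with $[i,r]=I_1$, $[r',l]=I_3$, and $j$ the right end of $I_4$. Then $\theta\geq c$, $N\leq C\ell$, and $n-r\geq\ell$ in every term. Since $m$ and $m^*$ decrease with the scale, we obtain
\[
C\ell\,\Big(\frac{\sup_nm_n^*(\ell)}{\inf_nm_n(C\ell)}\Big)^2\geq c\,\ell^z.
\]
The weights of $\ch^*$ are comparable to those of $\ch$ with $\alpha$ and $\beta$ exchanged. So the same argument applies to $\ch^*$.

In case iii, take $i\leq j\leq i+C\ell$ with $W_i-W_j\geq\Gamma(\ell)$. Shrinking $[i,j]$ if necessary, we may assume that on this interval $W$ is maximal at $i$ and minimal at $j$. Then Proposition \ref{prop:pars} applies with $r=r'=i$, $l=j$ and $\theta=c/N$, and $Z([i,j])\geq ce^{\Gamma(\ell)}$. Since $m^*\leq1$, it gives
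\[
\inf_nm_n(N)^2\leq CN^{9/2}e^{-\Gamma(\ell)}.
\]
As $N\leq C\ell$, this is statement iii. The conclusions of ii and iii each exclude a common uniform exponent, which completes the proof. \qed

\appendix

\section{Correlation inequalities}\label{app}

By the Trotter formula, the correlations of $\sigma_n(t)$ are limits of correlations of classical ferromagnets; see \cite{I}. They therefore inherit the following inequalities, which we state for a finite classical ferromagnet with nonnegative external field. For a set $\mathsf A$ of sites, let $\sigma_{\mathsf A}=\prod_{x\in\mathsf A}\sigma_x$.

The Griffiths inequalities state that $\av{\sigma_{\mathsf A}}$ is nonnegative and increases with all couplings and fields. In the quantum chain, this means that correlations increase when some $J_n$ is raised, some $h_n$ is lowered, or a spin is fixed to $+1$.

Newman's Gaussian inequality \cite{N} applies after the field is represented by one additional spin. It gives
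\begin{equation}\label{eq:gauss}
\av{\sigma_{\mathsf A}}\leq\sum_\pi\prod_{\mathsf B\in\pi}\av{\sigma_{\mathsf B}}.
\end{equation}
Here $\pi$ runs over the partitions of $\mathsf A$ into pairs if $|\mathsf A|$ is even, and into pairs and one singleton if $|\mathsf A|$ is odd.

Finally, let $\sigma'$ be an independent copy of $\sigma$, and put $s=(\sigma+\sigma')/2$ and $d=(\sigma-\sigma')/2$. The inequalities of Ginibre \cite{G} and Lebowitz \cite{L} state that
\begin{equation}\label{eq:leb}
0\leq\av{s_{\mathsf C}d_{\mathsf B}}\leq\av{s_{\mathsf C}}\av{d_{\mathsf B}}.
\end{equation}

\begin{lem}\label{lem:bc}
Let $\av\cdot_t$ be the state in which the field is multiplied by $t\in[0,1]$, and suppose that the field vanishes on $\mathsf A$. If $|\mathsf A|$ is even, then
\[
\av{\sigma_{\mathsf A}}_1-\av{\sigma_{\mathsf A}}_0\leq\sum_{\substack{\mathsf B\subset\mathsf A\\|\mathsf B|\text{ odd}}}\av{\sigma_{\mathsf B}}_1\max_{\mathsf C\subset\mathsf A\setminus\mathsf B}\av{\sigma_{\mathsf C}}_1\av{\sigma_{\mathsf A\setminus(\mathsf B\cup\mathsf C)}}_1.
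\]
\end{lem}

\begin{proof}
For $x\notin\mathsf A$, expanding $\sigma=s+d$ and $\sigma'=s-d$ gives
\[
\operatorname{Cov}(\sigma_{\mathsf A},\sigma_x)=2\sum_{|\mathsf B|\text{ odd}}\av{s_{\mathsf A\setminus\mathsf B}\,d_{\mathsf B}d_x}.
\]
All terms are nonnegative by \eqref{eq:leb}. The same identity for an odd set $\mathsf B$ therefore shows that $2\av{d_{\mathsf B}d_x}\leq\operatorname{Cov}(\sigma_{\mathsf B},\sigma_x)$. Using \eqref{eq:leb} again and summing against the field, we get
\[
\frac d{dt}\av{\sigma_{\mathsf A}}_t\leq\sum_{|\mathsf B|\text{ odd}}\av{s_{\mathsf A\setminus\mathsf B}}_t\,\frac d{dt}\av{\sigma_{\mathsf B}}_t.
\]
The factor $\av{s_{\mathsf A\setminus\mathsf B}}_t$ is an average of the products $\av{\sigma_{\mathsf C}}_t\av{\sigma_{\mathsf A\setminus(\mathsf B\cup\mathsf C)}}_t$, and these increase with $t$. Since $\av{\sigma_{\mathsf B}}_0=0$, integration over $t$ proves the lemma.
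\end{proof}

\begin{thebibliography}{99}

\bibitem{Ad} B. Adamczewski, \emph{Symbolic discrepancy and self-similar dynamics}, Ann. Inst. Fourier 54 (2004), 2201--2234.

\bibitem{BBT} P.-E. Berche, B. Berche and L. Turban, \emph{Marginal anisotropy in layered aperiodic Ising systems}, arXiv:cond-mat/9602037.

\bibitem{CHM} D. Chelkak, C. Hongler and R. Mahfouf, \emph{Magnetization in the zig-zag layered Ising model and orthogonal polynomials}, arXiv:1904.09168.

\bibitem{CW} D. Chelkak and Y. Wei, \emph{Strong RSW estimates for the FK-Ising model on s-embeddings}, arXiv:2610.11990.

\bibitem{DGY} D. Damanik, A. Gorodetski and W. Yessen, \emph{The Fibonacci Hamiltonian}, Invent. Math. 206 (2016), 629--692.

\bibitem{DMY} D. Damanik, P. Munger and W. Yessen, \emph{Orthogonal polynomials on the unit circle with Fibonacci Verblunsky coefficients, II. Applications}, J. Stat. Phys. 153 (2013), 339--362.

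\bibitem{DS} M. M. Doria and I. I. Satija, \emph{Quasiperiodicity and long-range order in a magnetic system}, Phys. Rev. Lett. 60 (1988), 444--447.

\bibitem{GM} M. Gallone and V. Mastropietro, \emph{Universality in the 2d quasi-periodic Ising model and Harris--Luck irrelevance}, arXiv:2304.01736.

\bibitem{G} J. Ginibre, \emph{General formulation of Griffiths' inequalities}, Comm. Math. Phys. 16 (1970), 310--328.

\bibitem{HGB} J. Hermisson, U. Grimm and M. Baake, \emph{Aperiodic Ising quantum chains}, J. Phys. A 30 (1997), 7315--7335.

\bibitem{H} B. Host, \emph{Valeurs propres des syst\`emes dynamiques d\'efinis par des substitutions de longueur variable}, Ergodic Theory Dynam. Systems 6 (1986), 529--540.

\bibitem{ITKS} F. Igl\'oi, L. Turban, D. Karevski and F. Szalma, \emph{Exact renormalization-group study of aperiodic Ising quantum chains and directed walks}, Phys. Rev. B 56 (1997), 11031.

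\bibitem{I} D. Ioffe, \emph{Stochastic geometry of classical and quantum Ising models}, in Lecture Notes in Math. 1970, Springer, 2009.

\bibitem{L} J. L. Lebowitz, \emph{GHS and other inequalities}, Comm. Math. Phys. 35 (1974), 87--92.

\bibitem{LM} J.-H. Li and R. Mahfouf, \emph{Conformal invariance in the quantum Ising model}, arXiv:2112.04811.

\bibitem{LSM} E. Lieb, T. Schultz and D. Mattis, \emph{Two soluble models of an antiferromagnetic chain}, Ann. Physics 16 (1961), 407--466.

\bibitem{Lu} J. M. Luck, \emph{Critical behavior of the aperiodic quantum Ising chain in a transverse magnetic field}, J. Stat. Phys. 72 (1993), 417--458.

\bibitem{N} C. M. Newman, \emph{Gaussian correlation inequalities for ferromagnets}, Z. Wahrsch. Verw. Gebiete 33 (1975), 75--93.

\bibitem{OFV} F. J. Oliveira Filho, M. S. Faria and A. P. Vieira, \emph{Strong disorder renormalization group study of aperiodic quantum Ising chains}, arXiv:1112.5141.

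\bibitem{Pa} J. Palmer, \emph{Planar Ising Correlations}, Birkh\"auser, 2007.

\bibitem{Pe} I. Peschel, \emph{Surface magnetization in inhomogeneous two-dimensional Ising lattices}, Phys. Rev. B 30 (1984), 6783.

\bibitem{Pf} P. Pfeuty, \emph{The one-dimensional Ising model with a transverse field}, Ann. Physics 57 (1970), 79--90.

\bibitem{Q} M. Queff\'elec, \emph{Substitution Dynamical Systems: Spectral Analysis}, 2nd ed., Lecture Notes in Math. 1294, Springer, 2010.

\bibitem{Tr} C. A. Tracy, \emph{Universality class of a Fibonacci Ising model}, J. Stat. Phys. 51 (1988), 481--490.

\bibitem{Y} W. N. Yessen, \emph{Properties of 1D classical and quantum Ising models: rigorous results}, Ann. Henri Poincar\'e 15 (2014), 793--828.

\end{thebibliography}

\end{document}
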